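# The KPZ fixed point for quasilinear singular SPDEs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quasilinear generalized (KPZ) equation on the line, driven by a spacetime white noise, when its three coefficients satisfy a fluctuation-dissipation relation that leaves two of them arbitrary. We prove that its solutions converge under the 1:2:3 scaling to the KPZ fixed point. The equation is fixed, no parameter is small, and the initial condition may be deterministic. In particular a flat interface has GOE Tracy–Widom fluctuations of order $t^{1/3}$.

**Contents.** 1. Introduction – 2. The setting – 3. The quasilinear semigroup – 4. Universality – 5. Deterministic initial conditions – A. Appendix

## 1 – Introduction

Let $\xi$ be a spacetime white noise on $(0,\infty)\times\mathbb R$. The quasilinear generalized (KPZ) equation
$$
\big(\partial_t-A(u)\partial_x^2\big)u=f(u)\xi+g(u)(\partial_xu)^2\tag{1.1}
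$$
describes an interface whose relaxation, noise and lateral growth depend on its height. None of its three products has a classical meaning.

Local solution theories for quasilinear singular SPDEs started with Otto & Weber [OW], Furlan & Gubinelli [FG], Bailleul, Debussche & Hofmanová [BDH] and Gerencsér & Hairer [GH]. Bailleul, Hoshino & Kusuoka [BHK] obtained the renormalized form of (1.1) in the whole subcritical range, assuming the convergence of a model. Models for variable coefficient operators were later built by Broux, Singh & Steele [BSS]. Bruned, Gerencsér & Nadeem [BGN] proved that for white noise the counterterms can be chosen local. They combined the chain rule with an Itô isometry to get global solutions. See also [BD] for rougher noises and [SS] for pathwise global existence in the semilinear case.

These works construct the solutions. We ask whether the solutions belong to the KPZ universality class. The strong universality conjecture predicts that after time $t$ a generic growing interface fluctuates by $t^{1/3}$ over distances $t^{2/3}$, and that it rescales to the KPZ fixed point of Matetski, Quastel & Remenik [MQR]. For constant coefficients this was proved by Quastel & Sarkar [QS] and Virág [V], and again by Wu [W], after the one-point results [ACQ, BQS]. These proofs rest on the exact solvability of that case. When $A$ is not constant, no change of unknown makes (1.1) linear, and the equation is not invariant under vertical shifts. We are not aware of an earlier result on its fluctuation exponents.

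We answer the question under one relation between the coefficients. Set $h=\vartheta(u)$, where $\vartheta'=\sqrt{2A}/f$, and assume that
$$
g=A\,\frac{\vartheta''}{\vartheta'}+\frac\lambda2\,\vartheta'\qquad\text{for a constant }\lambda\neq0.\tag{1.2}
$$
Up to a sign and a linear change of time, the chain rule turns (1.1) into
$$
\partial_th=\tfrac12a(h)\,\partial_x^2h+\tfrac12(\partial_xh)^2+\sqrt{a(h)}\,\xi .\tag{1.3}
$$
***We assume throughout that $a$ is smooth, bounded with all its derivatives, and that $\inf a>0$.*** It need not be periodic or close to a constant.

To give a meaning to (1.3), set
$$
q(z):=\exp\int_0^z\frac{dr}{a(r)},\qquad \Psi(z):=\int_{-\infty}^zq(r)\,dr .
$$
The chain rule gives $\partial_x^2\Psi(h)=q'(h)\{a(h)\partial_x^2h+(\partial_xh)^2\}$. In the spirit of [BGN], we define a solution of (1.3) to be an Itô solution of
$$
\partial_t\,q(h)=\tfrac12\partial_x^2\Psi(h)+\tfrac1{24}\,q'''(h)+\sqrt{a(h)}\,q'(h)\,\xi .\tag{1.4}
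$$
The term $q'''/24$ fixes the finite part of the renormalization. For $a=1$ one recovers the Cole–Hopf solution shifted by $t/24$.

Let $B$ be a two-sided Brownian motion with $B(0)=0$. Denote by $\nu$ the $\sigma$-finite law of $z+B$, where $z$ is distributed according to Lebesgue measure.

**1 – Theorem.** *For every locally bounded initial condition which is $o(|x|)$ at infinity, Equation (1.4) has a unique solution, defined for all times. The measure $\nu$ is invariant.*

Let $\mathcal L(s,x;t,y)$ be the directed landscape [DOV]. In our normalization the KPZ fixed point started from $h_0$ is
$$
\mathfrak h(t,y;h_0):=\sup_{x}\big\{h_0(x)+\mathfrak L(x;t,y)\big\},\qquad \mathfrak L(x;t,y):=2^{-1/3}\mathcal L\big(0,2^{-1/3}x;t,2^{-1/3}y\big).
$$
Set $\gamma(x):=(1+|x|)^{1/2}\log^{1/4}(2+|x|)$. Here is our main result.

**2 – Theorem.** *Let $h_0^\varepsilon$ be continuous functions that converge locally uniformly to $h_0$ and satisfy $|h_0^\varepsilon|\le C_0\gamma$. Let $h$ solve (1.4) with initial condition $\varepsilon^{-1}h_0^\varepsilon(\varepsilon^2\,\cdot)$, and set*
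$$
h^\varepsilon(t,x):=\varepsilon\,h(\varepsilon^{-3}t,\varepsilon^{-2}x).
$$
*As $\varepsilon\to0$, the finite dimensional distributions of $h^\varepsilon$ on $(0,\infty)\times\mathbb R$ converge to those of $\mathfrak h(\cdot,\cdot\,;h_0)$.*

The limit, its constants included, does not depend on $a$. For the solution started from $0$ one gets
$$
\lim_{t\to\infty}\mathbb P\big(2\,t^{-1/3}h(t,0)\le s\big)=F_{\rm GOE}(s).
$$
Brownian paths satisfy the growth condition, so the Baik–Rains limit of the stationary case is covered as well. We do not treat coefficients that violate (1.2), nor the narrow wedge initial condition. We work with (1.4) only and prove no statement about mollified noises.

The proof compares the semigroup of (1.4) with the Cole–Hopf semigroup in $L^2(\nu)$. The two generators differ by a symmetric form, so the difference of the semigroups is a convergent series. Energy estimates only show that its terms are bounded at large scales. They tend to zero for a geometric reason. The gradient of a macroscopic observable is carried by the points where polymers end, and these look like local maxima of the interface. The time-reversed flow quickly forgets what happens at such points. A weighted $L^2$ estimate and the Harris inequality turn this picture into a proof.

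The strategy of comparing a semigroup with a solvable one through Dirichlet forms, with a Lebesgue-distributed height, is due to Quastel & Sarkar [QS], who developed it for exclusion processes and the (KPZ) equation. The $L^2$ convergence of the Cole–Hopf semigroup and its duality also appear in the recent preprint [Gen]. A different integration by parts for $a=1$ is given by Gu & Quastel [GQ]. Monotonicity is used to pass from stationary to general data in [ACH]. Lacking invariance under vertical shifts, we supplement it with Sturm's principle on sign changes.

***Organization of the work –*** Section 2 treats the Itô equation and lists the facts that we quote about the case $a=1$. Section 3 proves an integration by parts formula and deduces the perturbation series and Theorem 1. Section 4 shows that the series vanishes at large scales. Section 5 proves Theorem 2. Two technical proofs are deferred to the Appendix.

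***Notations –*** *We write $\langle x\rangle:=1+|x|$, $(\varphi,\psi):=\int\varphi\psi\,dx$ and $\tau_xh:=h(x+\cdot)-h(x)$. The oscillation of $h$ on $[x-r,x+r]$ is denoted by $o_r(h,x)$. For $k\ge1$ we set*
$$
\Lambda_k(h,x):=\sup_z\,\langle z-x\rangle^{-1}e^{k\,o_1(h,z)} .
$$
*Then $\Lambda_k^j\le\Lambda_{jk}$ and $\Lambda_k(h,y)\le\langle x-y\rangle\Lambda_k(h,x)$. The set $\Omega$ of continuous functions with all $\Lambda_k$ finite carries $\nu$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\nu)$, $L^2(\nu\otimes dx)$ or $L^2(dt\otimes\nu\otimes dx)$, according to the context. Finally $(\iota F)(h):=F(-h)$.*

## 2 – The setting

The field $h^\varepsilon$ solves (1.4) with $a$ replaced by $a_\varepsilon:=\varepsilon a(\cdot/\varepsilon)$. After one such rescaling we can assume that $a\le1$. Then
$$
b:=a-1\quad\text{satisfies}\quad\|b\|_\infty<1 .
$$
We also write $b$ for the operator of multiplication by $b(h(x))$.

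### 2.1 – The Itô equation

In terms of $w=q(h)$, Equation (1.4) reads
$$
\partial_tw=\tfrac12\partial_x^2\Phi(w)+\mu(w)+\sigma(w)\xi .\tag{2.1}
$$
Here $\Phi'=a\circ q^{-1}$, and the functions $\Phi,\mu,\sigma$ are Lipschitz and vanish at $0$. We extend them to odd functions. A *solution* is an adapted process, continuous with values in distributions, such that $\int_0^T\!\int e^{-2|x|}w^2<\infty$ almost surely for all $T$ and (2.1) holds weakly.

**3 – Proposition.** *For $w_0\in L^2(e^{-2|x|}dx)$, Equation (2.1) has a solution, unique pathwise and in law. Let $d$ be the difference of two solutions driven by the same noise, and fix $t>0$.*

*(a) For $\varphi\in C_c^\infty$ one has $\mathbb E\,(d_t,\varphi(\cdot-y))^2\lesssim\int e^{-2|x-y|}d_0(x)^2dx$, uniformly in $y$.*

*(b) If $d_0\ge0$ then $d_t\ge0$.*

*(c) Assume that $d_0\le0$ on an interval and $d_0\ge0$ outside. Then almost surely there are no nonnegative test functions, with ordered supports $\operatorname{supp}\varphi_1<\operatorname{supp}\varphi_2<\operatorname{supp}\varphi_3$, such that the numbers $(d_t,\varphi_i)$ have the strict signs $-,+,-$.*

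*Proof –* Set $\omega(x)=\exp(-\sqrt{1+(x-y)^2})$ and $\|d\|_H^2=(\omega d,(\ell-\partial_x^2)^{-1}\omega d)$. Let $\alpha_0,\alpha_1,\alpha_2$ be bounded measurable functions with $\alpha_0\ge\inf a$. Multiplication by $\alpha_2d$, from $L^2$ to $H$, has squared Hilbert–Schmidt norm $\|\omega\alpha_2d\|_{L^2}^2/(2\sqrt\ell)$. Using $\omega u''=(\omega u)''-2(\omega'u)'+\omega''u$, we get for $\ell$ large
$$
\big((\alpha_0d)''+2\alpha_1d,\,d\big)_H+\|\alpha_2d\|_{\rm HS}^2\le-c\|\omega d\|_{L^2}^2+C\|d\|_H^2 .\tag{2.2}
$$
The difference of two solutions satisfies
$$
\partial_td=\tfrac12(\alpha_0d)''+\alpha_1d+\alpha_2d\,\xi\tag{2.3}
$$
with predictable coefficients of this type, given by difference quotients. So (2.1) is monotone and coercive. Existence, pathwise uniqueness and (a) follow from the variational theory [KR], and uniqueness in law from the Yamada–Watanabe theorem.

Now regard (2.3) as a linear equation. Approximate the $\alpha_i$ in measure by predictable coefficients with the same bounds, piecewise constant in time, smooth in space and constant outside a compact set, where the third one vanishes. Project $\xi$ on finitely many smooth spatial modes. Approximate $d_0$ by test functions with the same sign property. By (2.2) and dominated convergence, the corresponding solutions satisfy $\mathbb E\|d^n_t-d_t\|_H^2\to0$.

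Dividing $d^n$ by the stochastic exponential of its noise term gives a solution of a classical linear parabolic equation. That solution obeys the maximum principle. By Sturm's principle [Ma], it can show the pattern $-,+,-$ at time $t$ only if it does so at time $0$. Both properties pass to the limit. ▷

By (b), $w_t$ is a nonnegative measure when $w_0=q(h_0)$. We define $h(t,x)$ as the image by $q^{-1}$ of its upper density at $x$. The values $\pm\infty$ are allowed a priori, and Theorem 2 includes the fact that they have vanishing probability.

### 2.2 – The Cole–Hopf flow

Let $Z(s,x;t,y)$ be the Green function of $\partial_tZ=\frac12\partial_y^2Z+\frac1{24}Z+Z\xi$. Except in Section 5, $h_t$ denotes the solution for $a=1$ started from $h\in\Omega$, and $\rho_t^h(y;\cdot)$ is the associated polymer endpoint density:
$$
h_t(y):=\log\int Z(0,x;t,y)e^{h(x)}dx,\qquad\rho_t^h(y;x):=Z(0,x;t,y)\,e^{h(x)-h_t(y)} .
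$$
We use the following known facts. Below, $N_s$ is the heat kernel.

**(K1)** [AJRS] The field $Z$ is continuous and positive, satisfies the Chapman–Kolmogorov relation, and is independent over disjoint time intervals. Its law is invariant under translations and time reversal. The field $\hat Z_s(x,y):=Z(0,x;s,y)/N_s(y-x)$ is stationary in $(x,y)$, and $\sup_{s\le K}\mathbb E\sup_{[0,1]^2}\hat Z_s^{\,p}<\infty$ for all $K>0$ and $p\in\mathbb R$.

**(K2)** [QS, V, W] For $a=1$ and $h_0^\varepsilon=h_0$ continuous with at most linear growth, $h^\varepsilon$ converges in law to $\mathfrak h(\cdot,\cdot\,;h_0)$, locally uniformly. Likewise $K^{-1/3}\log Z(0,K^{2/3}x;Kt,0)$ converges to $\mathfrak L(x;t,0)$.

**(K3)** [BG, BQS] For $a=1$ the measure $\nu$ is invariant. For $h=B$ one has $\mathbb E\,h_t(0)^2\lesssim(1+t)^{2/3}$. (The reference bounds the variance. The mean is linear in $t$, so it vanishes by (K2).)

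**(K4)** [DOV, CH, MQR] For fixed $t$, the field $\mathfrak L(x;t,y)+(x-y)^2/2t$ is continuous and stationary, with sublinear growth. On compact intervals, the increments of $\mathfrak L(\cdot\,;t,0)$ have a law absolutely continuous with respect to Wiener measure. The process $\mathfrak h$ is Markov and preserves $\nu$.

Write $P_tF(h):=\mathbb EF(h_t)$, and let $L$ be the generator of $P$ in $L^2(\nu)$. We say that $F\in L^2(\nu)$ has gradient $DF\in L^2(\nu\otimes dx)$ if, for every $\varphi\in C_c^\infty$,
$$
F(h+\varphi)-F(h)=\int_0^1\big(DF(h+r\varphi),\varphi\big)\,dr\qquad\nu\text{-a.e.}
$$
The operator $D$ is closed, by the Cameron–Martin theorem.

For $\varphi\in C_c^\infty$ nonnegative and nonzero, set $E^a_\varphi(h):=e^{-(\varphi,q(h))}$. Let $\mathcal C_a$ be the span of the differences $E^a_\varphi-E^a_{\psi}$. Itô's formula for (1.4) leads to the operator
$$
L_aE^a_\varphi:=E^a_\varphi\Big\{-\tfrac12\big(\varphi'',\Psi(h)\big)-\tfrac1{24}\big(\varphi,q'''(h)\big)+\tfrac12\big(\varphi^2,(aq'^2)(h)\big)\Big\}.
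$$
With $X=(\varphi,q(h))$, both $L_aE^a_\varphi$ and $DE^a_\varphi$ are bounded by $C(X+X^2)e^{-X}e^{Co_r(h,0)}$ for some $r$. Moreover $\log X$ is a bi-Lipschitz function of a vertical shift of $h$. It follows that $\mathcal C_a\subset L^1\cap L^\infty\cap\operatorname{dom}D$ and $L_a\mathcal C_a\subset L^2$.

**4 – Lemma.** *The space $\mathcal C_1$ is a core for $L$, on which $L=L_1$. One has $\operatorname{dom}L\subset\operatorname{dom}D$. If $J\in C^2(\mathbb R)$ has bounded second derivative and $J(0)=J'(0)=0$, then*
$$
\langle J'(F),LF\rangle=-\tfrac12\langle J''(F)DF,DF\rangle\qquad(F\in\operatorname{dom}L).\tag{2.4}
$$

The proof is in Appendix A.1. In particular, for all $F\in L^2(\nu)$,
$$
\int_0^t\|DP_sF\|^2ds=\|F\|^2-\|P_tF\|^2\le\int\mathbb E|F(h_t)-F(h)|^2d\nu .\tag{2.5}
$$
For $F=f(h(x)/M)$ with $f\in C_c^\infty$, integrating first over the vertical shift and using (K3) gives
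$$
\int\mathbb E|F(h_t)-F(h)|^2d\nu\lesssim\|f'\|_{L^2}^2\,\frac{(1+t)^{2/3}}M .\tag{2.6}
$$

## 3 – The quasilinear semigroup

### 3.1 – An integration by parts formula

The next identity explains the term $q'''/24$ in (1.4).

**5 – Proposition.** *One has $L^*=\iota L\iota$. For $F\in\mathcal C_a$ and $G\in\operatorname{dom}L^*$,*
$$
\langle L_aF,G\rangle=\langle F,L^*G\rangle-\tfrac12\langle bDF,DG\rangle .\tag{3.1}
$$

*Proof –* We first prove (3.1) with $\iota L_1\iota$ in place of $L^*$, for $F=E^a_\varphi$ and $G=\iota E^1_\psi$. Set
$$
V_1(x,z)=-\varphi(x)q(z),\qquad V_2(x,z)=-\psi(x)e^{-z},\qquad V=V_1+V_2,
$$
so that $FG=\exp\int V(x,h(x))dx$. For functions of $(x,z)$, primes denote $z$-derivatives. Define
$$
l(x,z)=\mathbb E\,e^{\int_{-\infty}^xV(y,z+B(y-x))dy},\qquad r(x,z)=\mathbb E\,e^{\int_x^\infty V(y,z+B(y-x))dy}.
$$
Under $FG\,d\nu$ the variable $h(x)$ has density $\varrho=lr$. The Feynman–Kac formula gives
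$$
\partial_xl=\tfrac12l''+Vl,\qquad\partial_xr=-\tfrac12r''-Vr .
$$
All $z$-derivatives of $V$ are $O(|V|)$. So a product of $z$-derivatives of $l$ and $r$ is bounded by a multiple of $\mathbb E\exp(\frac12\int V(y,z+B(y-x))dy)$, which decays faster than exponentially as $|z|\to\infty$. This justifies the integrations by parts below.

Set $j=\frac12(lr'-l'r)$ and $\Pi=\frac14(lr''-2l'r'+l''r)$. Differentiation gives $\partial_x\varrho=-j'$ and $\partial_xj=-\Pi'-V'\varrho$. Hence
$$
\partial_x^2\varrho=\Pi''+(V'\varrho)' .\tag{3.2}
$$
One also has
$$
\partial_x\int l\,r'''dz=-\int l\,\big(3V'r''+3V''r'+V'''r\big)dz=-\int\big(3V'\Pi+\tfrac14V'''\varrho\big)dz .
$$
The integral $\int l\,r'''dz$ vanishes for $|x|$ large, since then $l=1$ or $r=1$. Therefore
$$
\iint\big(\tfrac12V'\Pi+\tfrac1{24}V'''\varrho\big)\,dz\,dx=0 .\tag{3.3}
$$
Use (3.2) in the terms containing $\varphi''$ and $\psi''$, together with $\Psi'=q=aq'$. This gives
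$$
\begin{aligned}
\langle L_aF,G\rangle&=\iint\big(\tfrac12V_1'\Pi+\tfrac1{24}V_1'''\varrho-\tfrac12a\,V_1'V_2'\varrho\big),\\
\langle F,\iota L_1\iota G\rangle&=\iint\big(-\tfrac12V_2'\Pi-\tfrac1{24}V_2'''\varrho-\tfrac12V_1'V_2'\varrho\big).
\end{aligned}
$$
By (3.3) the difference equals $-\frac12\iint bV_1'V_2'\varrho=-\frac12\langle bDF,DG\rangle$.

By linearity and Lemma 4, the identity extends to $F\in\mathcal C_a$ and $G\in\operatorname{dom}(\iota L\iota)$. For $a=1$ it says that $\iota L\iota\subset L^*$. Both operators generate contraction semigroups, so they are equal. ▷

### 3.2 – The perturbation series

For $v\in\mathcal K_T:=L^2([0,T]\times\Omega\times\mathbb R)$, define $\mathcal Gv(t)\in L^2(\nu)$ by
$$
\langle\mathcal Gv(t),G\rangle:=-\frac12\int_0^t\langle v_s,DP^*_{t-s}G\rangle\,ds .\tag{3.4}
$$
This makes sense because $P^*=\iota P\iota$ satisfies the energy identity in (2.5). Set $|\!|\!|u|\!|\!|:=\sup_{t\le T}\|u_t\|+\|Du\|_{\mathcal K_T}$.

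**6 – Lemma.** *Let $F\in L^2(\nu)$ and $v\in\mathcal K_T$. The function $u_t=P_tF+\mathcal Gv(t)$ is continuous in $L^2(\nu)$ and satisfies $Du\in\mathcal K_T$. For $J$ as in Lemma 4,*
$$
\int J(u_t)\,d\nu+\frac12\int_0^t\langle J''(u_s)Du_s,Du_s+v_s\rangle\,ds=\int J(F)\,d\nu .\tag{3.5}
$$
*In particular $\|D\mathcal Gv\|\le\|v\|$ and $|\!|\!|\mathcal Gv|\!|\!|\le2\|v\|$.*

*Proof –* Assume first that $F\in\operatorname{dom}L$ and that $v$ is smooth in time with values in $\operatorname{dom}D^*$. Then $u$ is a classical solution of $\partial_tu=Lu-\frac12D^*v$, and (3.5) follows from (2.4). For $F=0$ and $J(z)=z^2$ it reads
$$
\|u_t\|^2+\int_0^t\|Du_s\|^2ds=-\int_0^t\langle v_s,Du_s\rangle\,ds,
$$
which gives the two bounds. Together with (2.5), they extend the statement by density. ▷

Since $\|b\|_\infty<1$, the equation $u=P_\cdot F+\mathcal G(bDu)$ has a unique solution with $Du\in\mathcal K_T$. We denote it by $u_t=Q_tF$. Explicitly,
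$$
Q_tF-P_tF=\sum_{n\ge0}\mathcal G(bv^{(n)})(t),\qquad v^{(0)}=DP_\cdot F,\quad v^{(n+1)}=D\mathcal G(bv^{(n)}),\tag{3.6}
$$
with $\|v^{(n)}\|\le\|b\|_\infty^n\|DP_\cdot F\|$. By (2.5) and (2.6),
$$
\|Q_tF-F\|^2\lesssim\|f'\|_{L^2}^2\,\frac{(1+t)^{2/3}}M\qquad\text{for }F=f(h(x)/M).\tag{3.7}
$$

**7 – Proposition.** *The operators $Q_t$ form a Markov semigroup that preserves $\nu$. It is the transition semigroup of (1.4) for initial laws absolutely continuous with respect to $\nu$.*

Together with Proposition 3, this proves Theorem 1.

*Proof –* *Step 1: Markov property.* The semigroup property follows from uniqueness. With $v=bDu$ and $J$ convex, the second term of (3.5) is nonnegative. So $Q_t$ contracts $L^1$ and $L^2$ and preserves the condition $0\le F\le1$.

Let $F_M=f(h(0)/M)$, where $0\le f\le1$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Letting $M\to\infty$ in (3.7) gives $Q_t1=1$. By (3.4), (2.5) and (2.6), we have $\langle Q_tF-P_tF,F_M\rangle=O(M^{-1/2})$. So $\nu$ is invariant.

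*Step 2: Generator.* Let $F\in\mathcal C_a$. Apply (3.1) to $P_s^*G$ and integrate in $s$. This gives
$$
F=P_tF-\int_0^tP_sL_aF\,ds+\mathcal G(bDF)(t).
$$
The function $Q_tF-\int_0^tQ_sL_aF\,ds$ solves the same fixed point equation as the constant function $F$. Hence
$$
Q_tF=F+\int_0^tQ_sL_aF\,ds .\tag{3.8}
$$

*Step 3: Identification.* It suffices to consider an initial law with a bounded density, supported where $h(0)$ is bounded. Let $\hat h_t$ be the Markov process with this initial law and semigroup $Q$. It is stochastically continuous, so we can take a measurable version.

For $t\le T$ its law is bounded by $C\nu$, and (3.7) gives $\mathbb P(|\hat h_t(0)|>2M)\lesssim M^{-1/2}$. Thus
$$
\mathbb P\big(o_r(\hat h_t,x)>z\big)\lesssim Me^{-cz^2}+M^{-1/2}.
$$
Optimizing in $M$ shows that $o_r(\hat h_t,x)$ has Gaussian tails, uniformly in $x$ and $t\le T$.

Fix a nonzero test function $\varphi\ge0$ and set $Y_t=\log(\varphi,q(\hat h_t))$. A polynomial that vanishes at $0$ and $1$ maps $E^a_\varphi$ into $\mathcal C_a$. By $C^2$ approximation, (3.8) shows that for every $f\in C_c^\infty$ the process
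$$
f(Y_t)-\int_0^t\big(f'(Y_s)\beta_s+\tfrac12f''(Y_s)\kappa_s\big)ds
$$
is a martingale. Here $\beta$ and $\kappa$ are the drift and bracket density prescribed by Itô's formula for (1.4). Both are $O(e^{Co_r})$.

Truncations of $(\cdot-Y_s)^4$ give $\mathbb E|Y_t-Y_s|^4\lesssim|t-s|^2$. So $Y$ has a continuous version, which is a semimartingale with these characteristics. The second moment of $\sup_{t\le T}|Y_t-Y_0|$ is bounded uniformly over the translates of $\varphi$. The Borel–Cantelli lemma and the bound on oscillations then show that $w=q(\hat h)$ satisfies $\int_0^T\!\int e^{-2|x|}w^2<\infty$.

By Itô's formula and polarization,
$$
w_t-w_0-\int_0^t\big(\tfrac12\partial_x^2\Phi(w)+\mu(w)\big)ds
$$
is a continuous local martingale measure with intensity $\sigma(w)^2dx\,dt$. Dividing it by $\sigma(w)>0$ gives a white noise. So $w$ solves (2.1), and uniqueness in law concludes the proof. ▷

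## 4 – Universality

Fix points $y_1,\dots,y_n$ and $f\in C_c^\infty(\mathbb R^n)$. For $T\ge1$ set $y_i^T:=T^{2/3}y_i$ and
$$
F(h):=f\big(T^{-1/3}h(y_1^T),\dots,T^{-1/3}h(y_n^T)\big).
$$
***In this section the $L^2$ norms are taken with respect to $T^{-1/3}\nu$, and no constant depends on $T$.*** By Brownian scaling, $\|F\|$ does not depend on $T$.

**8 – Theorem.** *One has $\|Q_TF-P_TF\|\to0$ as $T\to\infty$.*

We prove that each term of (3.6) tends to zero, by splitting $\mathcal G$ according to the time lag $t-s$. For a bounded function $\theta$, let $\mathcal G_\theta$ be defined by (3.4) with an extra factor $\theta(t-s)$. Set
$$
\theta_K(s):=1\wedge(2-|s|/K)_+ .
$$

### 4.1 – Long time lags

The total influence of the point $x$ on the time-reversed flow is measured by
$$
m_r(h,x):=\mathbb E\int\rho_r^{-h}(y;x)\,dy,\qquad\bar m_K:=\frac1K\int_K^{2K}m_r\,dr .
$$

**9 – Lemma.** *Uniformly in $K$,*
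$$
|\!|\!|\mathcal G_{\theta_K}v|\!|\!|\lesssim\|v\|,\qquad|\!|\!|\mathcal G_{1-\theta_K}v|\!|\!|\lesssim\big\|(1\wedge\bar m_K)^{1/2}v\big\| .
$$

*Proof –* For $\theta(s)=e^{i\zeta s}$, the operator $\mathcal G_\theta$ is conjugate to $\mathcal G$ by a modulation in time. The function $\theta_K$ is a combination of two Fejér kernels, so it is the Fourier transform of a measure of total variation at most $3$. The first bound follows from Lemma 6.

Let $\tilde h_r:=-(-h)_r$ be the reversed flow and set
$$
\mathbf R_ru(h,x):=\mathbb E\int u(\tilde h_r,y)\,\rho_r^{-h}(y;x)\,dy .
$$
The Cauchy–Schwarz inequality gives $|\mathbf R_ru|^2\le m_r\,\mathbf R_r(u^2)$. The operator $\mathbf R_r$ preserves integrals against $\nu\otimes dx$, because $\rho_r(y;\cdot)$ is a probability density and $\nu$ is invariant. Hence
$$
\|m_r^{-1/2}\mathbf R_ru\|\le\|u\| .\tag{4.1}
$$
The chain rule gives $DP_r^*G=\mathbf R_rDG$ for $G\in\iota\mathcal C_1$. By Lemma 4 and (4.1), this extends to $G\in\operatorname{dom}L^*$.

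Let $v'$ be the image of $m_r^{1/2}v$ by the adjoint of the contraction in (4.1). Then (3.4) shows that $\mathcal G_{\mathbf 1_{(r,\infty)}}v(t)=\mathbf 1_{t>r}\,\mathcal Gv'(t-r)$, and $\|v'\|\le\|m_r^{1/2}v\|$. Averaging over $r\in[K,2K]$ gives
$$
|\!|\!|\mathcal G_{1-\theta_K}v|\!|\!|\le2\|\bar m_K^{1/2}v\| .
$$
Use this for $v\mathbf 1_{\bar m_K\le1}$. For $v\mathbf 1_{\bar m_K>1}$, use the first bound and Lemma 6. ▷

Although $\bar m_K(B,0)$ has mean one, it is typically small.

**10 – Lemma.** *As $K\to\infty$, $\bar m_K(B,0)$ tends to $0$ in probability.*

*Proof –* By symmetry we can consider $\bar m:=\bar m_K(-B,0)$. Let $\kappa$ be uniform on $[1,2]$ and independent of everything else, and sample $X$ from $\rho^B_{\kappa K}(0;\cdot)$. Translation invariance gives $\mathbb E[\bar m\mathbf 1_{B\in A}]=\mathbb P(\tau_XB\in A)$ for every event $A$. Thus
$$
\mathbb E[1\wedge\bar m]\le\mathbb P(B\notin A)+\mathbb P(\tau_XB\in A).\tag{4.2}
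$$
For $R>0$, Gaussian integration by parts gives
$$
R\,\mathbb P(X>R)\le\mathbb E[X_+\wedge R]=\mathbb E[h_{\kappa K}(0)B(R)]\lesssim K^{1/3}R^{1/2},
$$
by (K3). The same holds for $-X$, so $K^{-2/3}X$ is tight.

Set $\hat B=K^{-1/3}B(K^{2/3}\cdot)$. The density of $K^{-2/3}X$ is proportional to $\exp\{K^{1/3}(\hat B+\mathfrak L_K)\}$, where $\mathfrak L_K$ is independent of $B$ and converges to $\mathfrak L(\cdot\,;\kappa,0)$ by (K2). In any joint subsequential limit, the point $X_\infty$ is therefore a local maximum of $B+\mathfrak L(\cdot\,;\kappa,0)$.

Consider the statistic
$$
S_n(B):=\frac1n\sum_{j=1}^n2^{j/2}B(2^{-j}).
$$
By ergodicity of scaling, $S_n(B)\to0$ almost surely. We claim that almost surely $S_n(\tau_xB)\to-2/\sqrt\pi$ at every local maximum $x$ of $B+\mathfrak L$.

By (K4) we may replace $\mathfrak L$ by an independent Brownian motion $B'$. Write $B=(U+U')/\sqrt2$, where $U=(B+B')/\sqrt2$ and $U'=(B-B')/\sqrt2$ are independent. Each local maximum is the maximizer of $U$ on a rational interval. There $S_n(\tau_xU')\to0$ by independence. To the right of $x$, the process $-\tau_xU$ is a Brownian meander [De], whose law is absolutely continuous with respect to that of the three-dimensional Bessel process. So $S_n(\tau_xU)\to-2\sqrt{2/\pi}$, which proves the claim.

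Take $A=\{S_n(\hat B)\ge-1/2\}$ in (4.2). Let $K\to\infty$ along the subsequence, and then $n\to\infty$. Both terms vanish. ▷

### 4.2 – A weight that dominates the gradients

Define
$$
W_t(h,x):=T^{-1/3}\sum_{i}\mathbb E\Big[e^{-T^{-1/3}|h_t(y_i^T)|}\rho_t^h(y_i^T;x)\Big],\qquad\overline W_t:=\langle\cdot\rangle^{-2}*W_t ,
$$
where the convolution acts on $x$. For $t=0$ we read $\rho_0(y;\cdot)=\delta_y$. Note that $\overline W_t(h,y)\le\langle x-y\rangle^2\,\overline W_t(h,x)$.

Item (c) below is the core of the argument. It says that this weight does not charge the points that influence the reversed flow.

**11 – Lemma.** *For every $k$, the following holds in $\mathcal K_T$.*

*(a) $\sup_T\|\Lambda_k\overline W\|<\infty$.*

*(b) $\sup_T\|o_\delta\Lambda_k\overline W\|\to0$ as $\delta\to0$.*

*(c) $\sup_T\|(1\wedge\bar m_K)^{1/2}\Lambda_k\overline W\|\to0$ as $K\to\infty$.*

*(d) $\|\mathbf 1_{t\ge T-K}\Lambda_k\overline W\|\to0$ as $T\to\infty$, for fixed $K$.*

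*Proof –* Set $p_t(h,x):=\sum_i\mathbb E\rho_t^h(y_i^T;x)$ and
$$
\pi_T(B):=T^{-2/3}\int_0^T\!\!\int p_t\big(B(\cdot-y),y\big)^2dy\,dt .
$$
By Minkowski's inequality, the norm of $z\mapsto W_t(h+z,y)$ in $L^2(T^{-1/3}dz)$ is at most $T^{-1/3}p_t(h,y)$. So for a function of the form $Y(h,x)=Y(\tau_xh)$, the Cauchy–Schwarz inequality gives
$$
\|Y\overline W\|^2\le2\int\langle x\rangle^{-2}\,\mathbb E\big[\pi_T(B)\,Y(\tau_xB)^2\big]dx .\tag{4.3}
$$
We record three properties of $\pi_T$.

*Its mean is bounded.* Apply (2.5) and (2.6) to $f_0(h(y)/M)$, for a nonzero $f_0\in C_c^\infty$. After a change of variable in the vertical shift,
$$
\int_0^T\!\!\iint\mathbb E_B\Big(\mathbb E_\xi\big[f_0'\big(z+h_t(y)/M\big)\rho_t^B(y;x)\big]\Big)^2dz\,dx\,dt\lesssim T^{2/3}.
$$
Letting $M\to\infty$, Fatou's lemma gives $\mathbb E\pi_T\lesssim1$.

*It is a decreasing function of $B$.* Indeed
$$
\rho_t^{B(\cdot-y)}(y_i^T;y)=\frac{Z(0,y;t,y_i^T)}{\int Z(0,x;t,y_i^T)\,e^{B(x-y)}dx}.
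$$

*It has a bounded effect on local statistics.* Let $I$ be an interval and $o_I$ the oscillation of $B$ on $I$. Write $B=B^I+B'$, where $B^I(0)=0$ and $B^I$ carries the increments of $B$ in $I$. The two parts are independent and $\|B^I\|_\infty\le o_I$. By the last display, $\pi_T(B)/\pi_T(B')$ lies between $e^{-2o_I}$ and $e^{2o_I}$. Hence $\mathbb E\pi_T(B')\lesssim1$, and for every function $Y\ge0$ of $B^I$,
$$
\mathbb E[\pi_TY]\le C_{|I|}\,\mathbb E[e^{2o_I}Y].\tag{4.4}
$$

Item (a) follows from (4.3), (4.4) and the bound $\Lambda_k(B,x)^2\lesssim\sum_{j\in\mathbb Z}\langle j\rangle^{-2}e^{2k\,o_2(B,x+j)}$. Since $\|Y\Lambda_k\overline W\|^2\le\|\Lambda_{2k}\overline W\|\,\|Y^2\overline W\|$, we can drop $\Lambda_k$ in the other items. Item (b) then follows from (4.3) and (4.4). For (d), the function $\langle\cdot\rangle^{-2}*p_t$ is bounded in $L^1\cap L^\infty$, so $\|\mathbf 1_{t\ge T-K}\overline W\|^2\lesssim KT^{-2/3}$.

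For (c), fix $x$. The function $Y_K(B):=e^{B(x)}\bar m_K(B,x)$ is *increasing* in $B$, and it tends to $0$ in probability by Lemma 10. The Harris inequality applies to Wiener measure, as one sees by conditioning on dyadic increments directed away from the origin. It gives
$$
\mathbb E[\pi_T\,(1\wedge Y_K)]\le\mathbb E[\pi_T]\;\mathbb E[1\wedge Y_K],
$$
which tends to $0$ uniformly in $T$. Now
$$
1\wedge\bar m_K(B,x)\le(1+e^{-B(x)})(1\wedge Y_K).
$$
The Cauchy–Schwarz inequality and (4.4) show that $\sup_T\mathbb E[\pi_T(1\wedge\bar m_K(B,x))]\to0$. We conclude by dominated convergence in (4.3). ▷

### 4.3 – Short time lags

We now show that short lags preserve domination by $\overline W$. We write $d^nG(h)$ for the $n$-th derivative at $0$ of the map $g\mapsto G(h+g)$ on $C_b(\mathbb R)$.

**12 – Definition.** *A measurable family $(G_t)_{t\le T}$ of functions on $\Omega$, depending also on $T$, is **tame** if it has the following two properties.*

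- *The maps $g\mapsto G_t(h+g)$ are smooth. They are bounded, as is each of their derivatives, uniformly in $T,t,h$.*
- *For all $n\ge0$ and $c>0$ there are $C,k$ such that, whenever $|\varphi|\le e^{-c|\cdot-x|}$ and $\|g_i\|_\infty\le1$,*
$$
\big|d^{n+1}G_t(h)[\varphi,g_1,\dots,g_n]\big|\le C\Lambda_k(h,x)\overline W_t(h,x).\tag{4.5}
$$

*It is **regular** if in addition $dG_t(h)$ has, on compactly supported directions, a density $D_xG_t(h)$ such that for $|r|\le\delta\le1$*
$$
|D_xG_t|\le C\Lambda_k\overline W_t,\qquad|D_{x+r}G_t-D_xG_t|\le C\big(o_\delta+\varpi(\delta)\big)\Lambda_k\overline W_t .\tag{4.6}
$$
*The right-hand sides are evaluated at $(h,x)$, and $\varpi$ is a bounded deterministic function with $\varpi(0+)=0$.*

**13 – Lemma.** *The family $P_tF$ is tame. If $G$ is tame, then the families*
$$
\mathbf 1_{t\ge1}P_1G_{t-1}\qquad\text{and}\qquad\int_0^t\theta_K(s)P_sG_{t-s}\,ds
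$$
*are regular, for every $K\ge1$.*

*Proof –* We have $(h+g)_s(y)-h_s(y)=\log\int e^{g}\rho_s^h(y;\cdot)$. This defines a smooth map of $C_b$ into itself, whose derivatives are the joint cumulants of the directions under $\rho_s^h(y;\cdot)$. A cumulant of directions bounded by $1$ is bounded. If one direction is $\varphi$, the cumulant is $O(\int|\varphi|\rho_s^h(y;\cdot))$.

Each derivative of $f$ at $(z_1,\dots,z_n)$ is $O(e^{-|z_i|})$ for every $i$. So the chain rule bounds the left side of (4.5), for $P_tF$, by $C\int|\varphi|W_t\lesssim\overline W_t(h,x)$. This proves the first claim.

Now let $s\le2K$. By Lemma 16(a) of the Appendix, a cumulant containing $\varphi$ is bounded by $Cs^{-1/2}\Gamma^2\Lambda_2(h,x)e^{-c'|y-x|}$, where $\Gamma$ has moments of all orders. The chain rule, (4.5) and Lemma 16(b),(c) give
$$
\begin{aligned}
\big|d^{n+1}P_sG_t(h)[\varphi,g_1,\dots,g_n]\big|&\lesssim s^{-1/2}\Lambda_2(h,x)\,\mathbb E\big[\Gamma^2\Lambda_k(h_s,x)\overline W_t(h_s,x)\big]\\
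&\lesssim s^{-1/2}\Lambda_{k'}(h,x)\overline W_{t+s}(h,x).
\end{aligned}
$$
The density is $D_xP_sG_t=\mathbb E\,dG_t(h_s)[\rho_s^h(\cdot\,;x)]$, and it obeys the same bound.

For its increments, use $|u-u'|\le(u+u')(1\wedge|\log(u/u')|)$. For $|r|\le\delta$ this gives
$$
|\rho_s^h(y;x+r)-\rho_s^h(y;x)|\lesssim s^{-1/2}\Gamma^2\Lambda_2(h,x)\,e^{-c'|y-x|}\big(o_\delta(h,x)+\Delta_s(\delta)\big),
$$
where
$$
\Delta_s(\delta):=\sup_{y,\,|r|\le\delta}e^{-c'|y-x|}\Big(1\wedge\Big|\log\frac{Z(0,x+r;s,y)}{Z(0,x;s,y)}\Big|\Big).
$$
This variable is bounded by $1$, tends to $0$ with $\delta$, and has a law that does not depend on $(h,x)$. So (4.6) holds for $P_sG_{t-s}$, with a factor $s^{-1/2}$ and with $\varpi(\delta)=\|\Delta_s(\delta)\|_{L^4}$. Take $s=1$, or integrate in $s$. ▷

The distribution $D^*(bDG)$ need not be a function. The next lemma replaces it by a tame family.

**14 – Lemma.** *Let $G$ be regular and let $\epsilon>0$. There is a field $v$ such that*
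$$
\sup_T\|v-bDG\|\le\epsilon,\qquad|v|\lesssim\Lambda_k\overline W,
$$
*and $\mathcal G_{\theta_K}v$ is regular for every $K\ge1$.*

*Proof –* Let $\eta$ be a standard mollifier supported in $[-\delta,\delta]$, with $\delta\le1/2$, and set $\eta_y=\eta(\cdot-y)$. Pick $\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=1$. Define
$$
\alpha_y(h):=b\big((h,\eta_y)\big)\,\chi\big(\delta^2(h,\eta_y'')\big),\qquad v_t(h,x):=\int\eta_y(x)\,\alpha_y(h)\,dG_t(h)[\eta_y]\,dy .
$$
For $|y-x|\le\delta$ we have $|\alpha_y-b(h(x))|\lesssim o_{2\delta}(h,x)$. By (4.6),
$$
|v|\lesssim\Lambda_k\overline W,\qquad|v-bDG|\lesssim\big(o_{2\delta}+\varpi(2\delta)\big)\Lambda_k\overline W .
$$
Using Lemma 11(a),(b), we fix $\delta$ such that $\|v-bDG\|\le\epsilon$ for all $T$.

The logarithmic derivative of $\nu$ in the direction $\eta_y$ is $(h,\eta_y'')$, and $\alpha_y$ has compact support along each line with this direction. Integrating by parts along these lines gives $\langle v_t,DU\rangle=\int H_tU\,d\nu$ for $U\in L^1\cap\operatorname{dom}D$, where
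$$
H_t:=-\int\Big(\alpha_y\,d^2G_t[\eta_y,\eta_y]+\beta_y\,dG_t[\eta_y]\Big)dy,\qquad\beta_y:=d\alpha_y[\eta_y]+(h,\eta_y'')\alpha_y .
$$
We check that this integral converges absolutely and that $H$ is tame. Thanks to $\chi$, the functions $\alpha_y$ and $\beta_y$ are bounded with all their derivatives. They depend only on the restriction of $h$ to $[y-1,y+1]$.

Let $\mathsf b$ be a bounded bilinear form on $C_b$. Take finitely many numbers $c_j=\pm1$ and independent uniform signs $s_j$. Then
$$
\sum_jc_j\,\mathsf b[\eta_{y+2j},\eta_{y+2j}]=\mathbb E\,\mathsf b\Big[\sum_js_jc_j\eta_{y+2j},\sum_js_j\eta_{y+2j}\Big]\le\|\mathsf b\|\,\|\eta\|_\infty^2 ,
$$
because the supports are disjoint. Hence $\int|\mathsf b[\eta_y,\eta_y]|\,dy\lesssim\|\mathsf b\|$. The analogous bound for linear forms is immediate.

Applied to the derivatives of $G_t$, these bounds show that $H_t$ can be differentiated under the integral, with bounded derivatives. They also give (4.5) for the terms in which the direction $\varphi$ falls on $G_t$. The terms in which it falls on $\alpha_y$ or $\beta_y$ are bounded by
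$$
C\int e^{-c|y-x|}\Lambda_k(h,y)\overline W_t(h,y)\,dy\lesssim\Lambda_k(h,x)\overline W_t(h,x).
$$
So $H$ is tame. Testing (3.4) against $\iota\mathcal C_1$ gives $\mathcal G_{\theta_K}v(t)=-\frac12\int_0^t\theta_K(s)P_sH_{t-s}\,ds$, which is regular by Lemma 13. ▷

### 4.4 – Proof of Theorem 8

Let $\mathcal O$ be the set of families $u=(u^T)_{T\ge1}$, with $u^T\in\mathcal K_T$, that have the following property: for every $\epsilon>0$ there is a regular $G$ such that $\limsup_{T\to\infty}\|u-DG\|\le\epsilon$.

First, $v^{(0)}=DP_\cdot F$ belongs to $\mathcal O$. Indeed $\mathbf 1_{t\ge1}P_tF$ is regular by Lemma 13, and $\int_0^1\|DP_tF\|^2dt\lesssim T^{-2/3}$ by (2.5) and (K3).

Next let $u\in\mathcal O$ and $\epsilon>0$. Choose $G$ as above, and then $v$ as in Lemma 14. Write
$$
\mathcal G(bu)=\mathcal G(bu-v)+\mathcal G_{1-\theta_K}v+\mathcal G_{\theta_K}v .
$$
By Lemma 6, the first term has $\limsup_T|\!|\!|\cdot|\!|\!|\le4\epsilon$. By Lemmas 9 and 11(c), we can fix $K$ such that the second has $|\!|\!|\cdot|\!|\!|\le\epsilon$ for all $T$. The third is regular. Its value at time $T$ depends only on $\mathbf 1_{t\ge T-2K}v$, so it tends to $0$ by Lemmas 9 and 11(d). Since $\epsilon$ is arbitrary,
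$$
D\mathcal G(bu)\in\mathcal O\qquad\text{and}\qquad\|\mathcal G(bu)(T)\|\to0 .
$$
By induction all the $v^{(n)}$ belong to $\mathcal O$, and each term of (3.6) tends to $0$ at $t=T$. The $n$-th term is bounded by $2\|b\|_\infty^{n+1}\|F\|$, so the sum tends to $0$ as well. ▷

## 5 – Deterministic initial conditions

In this section all solutions are those of (1.4) with coefficient $a_\varepsilon$, and $q_\varepsilon=q(\cdot/\varepsilon)$. Let $Q^\varepsilon$ be their semigroup. By scaling, (3.7) holds for $Q^\varepsilon$ uniformly in $\varepsilon\le1$.

**15 – Corollary.** *Let $0<\nu(A)<\infty$. The solution started from $\nu(\cdot\,|A)$ converges in law, at finitely many times and locally uniformly in space, to $\mathfrak h$ started from $\nu(\cdot\,|A)$.*

*Proof –* Let $P^\varepsilon$ be the rescaled Cole–Hopf semigroup and $P^0$ the semigroup of $\mathfrak h$. Take $F=f(h(y_1),\dots,h(y_n))$ with $0\le f\in C_c^\infty$. By (K2), $P_t^\varepsilon F\to P^0_tF$ almost everywhere. These functions are uniformly bounded and have the same integral, so the convergence holds in $L^2(\nu)$.

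Theorem 8 with $T=\varepsilon^{-3}t$ gives $Q_t^\varepsilon F\to P_t^0F$. By density, the contractions $Q_t^\varepsilon$ converge strongly. The Markov property then gives the convergence of finite dimensional distributions. Tightness in space holds because the law at each time is bounded by $\nu/\nu(A)$. ▷

A Brownian path cannot stay above $h_0$ on the whole line. We therefore use one barrier at each scale, and link the barriers by Sturm's principle.

*Proof of Theorem 2 –* *Step 1: The barriers.* Fix $\delta\in(0,1)$ and a large $R$. For $k\ge0$ set
$$
R_k=4^kR,\qquad x_k=R_k/2,\qquad M_k=(C_0+1)\gamma(R_k),
$$
so that $1.9\le M_{k+1}/M_k\le2.1$. Let $g=h_0+\delta$ on $[-R,R]$, and $g=M_k$ on $\{R_{k-1}<|x|\le R_k\}$ for $k\ge1$. Then $h_0^\varepsilon\le g$ for $\varepsilon$ small.

Let $A_k$ be the set of continuous functions $\beta$ such that:

1. $\beta\ge g$ on $[-R_k,R_k]$, and $|\beta|\le g$ outside;
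2. $\beta(\pm x_k)\in[5M_k,6M_k]$;
3. if $k\ge1$, then $\beta(\pm x_{k-1})\in[M_{k-1},2M_{k-1}]$;
4. if $k=0$, then $\beta\le h_0+2\delta$ on $[-R/4,R/4]$ and $\beta\le7M_0$ on $[-R,R]$.

These sets have finite measure. We claim that $\nu(A_k)\ge1$ for all $k\ge1$, if $R$ is large.

Consider the piecewise affine function on $[-R_k,R_k]$ that equals $1.5M_{k-1}$ for $|x|\le x_{k-1}$, equals $5.5M_k$ for $R_{k-1}\le|x|\le x_k$, and equals $1.3M_k$ at $\pm R_k$. Its Dirichlet energy is $O(M_k^2/R_k)=O(\sqrt{\log R_k})$. By the Cameron–Martin formula, the tube of radius $M_k/10$ around it has measure at least $cM_ke^{-C\sqrt{\log R_k}}$.

A path in the tube belongs to $A_k$ if $|\beta(x)-\beta(\pm R_k)|\le g(x)/4$ for $\pm x>R_k$. This independent event has probability close to $1$, by the law of the iterated logarithm. The claim follows. The same argument with a thin tube gives $\nu(A_0)>0$.

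Let $\beta_k$ have law $\nu(\cdot\,|A_k)$, independently of the noise. Let $h^k$ and $h^g$ be the solutions started from $\beta_k$ and $g$, all with the same noise. Write $w^k,w^g$ for their images by $q_\varepsilon$.

*Step 2: The barriers stay ordered.* Fix $t>0$. Let $\mathcal E_t$ be the event that, for all $k\ge0$,
$$
h^k(t,x)\ge4M_k\quad\text{and}\quad h^{k+1}(t,x)\le3M_k\qquad\text{whenever }\big||x|-x_k\big|\le1 .
$$
Let $k\ge1$. Take $F=f(h(x_k)/M_k)$, where $0\le f\le1$ equals $1$ on $[5,6]$ and is supported in $[4.5,6.5]$. Since $\nu(A_k)\ge1$, (3.7) gives
$$
\mathbb P\big(h^k(t,x_k)\notin[4.5M_k,6.5M_k]\big)\le\|Q_t^\varepsilon F-F\|\lesssim M_k^{-1/2}.
$$
The law of $h^k(t,\cdot)$ is bounded by $\nu$. So the probability that $h^k(t,x_k)$ lies in this range while $o_1(h^k(t,\cdot),x_k)>M_k/2$ is $O(M_ke^{-cM_k^2})$. The same estimates apply at $-x_k$, and to the condition on $h^{k+1}$ for all $k\ge0$.

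For $h^0$ we use Corollary 15 and the bound $\mathfrak h(t,y;\beta_0)\ge5M_0+\mathfrak L(\pm x_0;t,y)$. Summing over $k$, we obtain
$$
\lim_{R\to\infty}\liminf_{\varepsilon\to0}\mathbb P(\mathcal E_t)=1 .\tag{5.1}
$$

*Step 3: Descending from infinity.* We show that, almost surely on $\mathcal E_t$,
$$
h^g(t,x)\le h^0(t,x)\qquad\text{for }|x|<x_0-1 .\tag{5.2}
$$
Let $\varphi_k^\pm$ be the translates to $\pm x_k$ of a smooth probability density supported in $(-1,1)$. Call $k$ *good* if $(w_t^g-w_t^k,\varphi_k^\pm)<0$ for both signs.

If $k$ is good, condition 1 and Proposition 3(c) give $w_t^g\le w_t^k$ on $\{|x|<x_k-1\}$. On $\mathcal E_t$ this implies that $k-1$ is good. It remains to see that all large $k$ are good, for fixed $\varepsilon$.

Let $\hat g$ equal $g$ on $[-R_{k+1},R_{k+1}]$ and $\beta_{k+1}$ outside. Then $w^{\hat g}_t\le w_t^{k+1}$ by Proposition 3(b). By Proposition 3(a),
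$$
\mathbb E\,(w_t^g-w_t^{\hat g},\varphi_k^\pm)^2\le C_\varepsilon\int_{|x|>R_{k+1}}e^{-2|x\mp x_k|}q_\varepsilon(g(x))^2dx\le C_\varepsilon e^{-2R_k}.
$$
By the Borel–Cantelli lemma, these pairings are eventually smaller than $e^{-R_k/2}$. On $\mathcal E_t$ we have
$$
(w_t^k-w_t^{k+1},\varphi_k^\pm)\ge q_\varepsilon(4M_k)-q_\varepsilon(3M_k)\ge e^{-C_\varepsilon M_k}.
$$
Since $M_k=o(R_k)$, all large $k$ are good. This proves (5.2).

*Step 4: Conclusion.* Fix finitely many points $(t_i,y_i)$ and a bounded increasing Lipschitz function $\Theta$. We have $h^\varepsilon\le h^g$ by Proposition 3(b). So (5.1), (5.2) and Corollary 15 give
$$
\limsup_{\varepsilon\to0}\mathbb E\,\Theta\big((h^\varepsilon(t_i,y_i))_i\big)\le\mathbb E\,\Theta\big((\mathfrak h(t_i,y_i;\beta_0))_i\big)+e(R),
$$
with $e(R)\to0$ as $R\to\infty$. By conditions 1 and 4,
$$
\mathfrak h(t,y;\beta_0)\le\max\Big\{\mathfrak h(t,y;h_0)+2\delta,\ \sup_{|x|\ge R/4}\big(C\gamma(x)+\mathfrak L(x;t,y)\big)\Big\}.
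$$
The last supremum tends to $-\infty$ by (K4). Letting $R\to\infty$ and then $\delta\to0$ bounds the upper limit by $\mathbb E\,\Theta((\mathfrak h(t_i,y_i;h_0))_i)$.

For the lower limit, build $g$ and the $A_k$ from $-h_0$, and start the solutions from $-g$ and $-\beta_k$. Steps 2 and 3 apply with all orderings reversed, with two changes:

- For $k=0$, Step 2 needs an upper bound near $\pm x_0$. We add to $A_0$ the condition $\beta\ge5M_0$ on $\{||x|-x_0|\le R/8\}$, which keeps $\nu(A_0)>0$. Since $-\beta_0\le C\gamma$ elsewhere, (K4) shows that $\mathfrak h(t,y;-\beta_0)<-4M_0$ for $||y|-x_0|\le1$, with probability tending to $1$.
- In Step 3 the gap is $q_\varepsilon(-3M_k)-q_\varepsilon(-4M_k)$, which is still at least $e^{-C_\varepsilon M_k}$.

Finally,
$$
\mathfrak h(t,y;-\beta_0)\ge\sup_{|x|\le R/4}\big(h_0(x)+\mathfrak L(x;t,y)\big)-2\delta,
$$
which gives the matching lower bound. Convergence of the expectations for all such $\Theta$ implies convergence in law. ▷

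## A – Appendix

### A.1 – Proof of Lemma 4

Write $E_\psi=E^1_\psi$. Suppose that $U\in L^2+L^\infty$ is orthogonal to $\mathcal C_1$. Under the finite signed measure $U(E_{\psi_0}-E_{2\psi_0})\nu$, the field $e^h$ has a vanishing Laplace functional. So $U=0$, and $\mathcal C_1$ is dense. Itô's formula gives $\mathcal C_1\subset\operatorname{dom}L$, with $L=L_1$ there.

To prove that $\mathcal C_1$ is a core, let $U\in L^2$ be orthogonal to $(1-L)\mathcal C_1$. By time reversal, $P_tE_\psi=\mathbb EE_{\psi_t}$, where $\psi_t$ solves the linear equation of Section 2.2 started from $\psi$. Set $\psi_t^\delta=\chi_\delta\,(\eta_\delta*\psi_t)$. Here $\eta_\delta$ is an even mollifier and $\chi_\delta=\chi(\delta\,\cdot)$ is a cutoff equal to $1$ on $[-1/\delta,1/\delta]$. Itô's formula gives
$$
\mathbb EE_{\psi_t^\delta}=E_{\psi_0^\delta}+\int_0^t\mathbb E\big[L_1E_{\psi_s^\delta}+(Y_1+Y_2)E_{\psi_s^\delta}\big]ds,
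$$
where
$$
\begin{aligned}
2Y_1&=\big((\psi_s^\delta)''-\chi_\delta\,\eta_\delta''*\psi_s,\ e^h\big),\\
2Y_2&=\big(\psi_s^2,(\eta_\delta*(\chi_\delta e^h))^2\big)-\big((\psi_s^\delta)^2,e^{2h}\big).
\end{aligned}
$$
Integrating over the vertical shift gives
$$
\|Y_jE_{\psi_s^\delta}\|^2=c_j\,\mathbb E_B\big[Y_j(B)^2(\psi_s^\delta,e^B)^{-2j}\big].
$$
By (K1), $(\psi_s^\delta,e^B)$ has negative moments bounded uniformly in $s\le t$ and small $\delta$. The function $\psi_s$ is continuous and its moments have Gaussian decay in space. So $Y_j(B)\to0$ in every $L^p$, boundedly in $s$, and the error terms vanish as $\delta\to0$. Likewise $\mathbb E\|E_{\psi_s^\delta}-E_{\psi_s}\|\to0$.

Now subtract the identities for two functions $\psi,\psi'$ and pair with $U$. The bounded function $u(t)=\langle U,P_t(E_\psi-E_{\psi'})\rangle$ satisfies $u'=u$. So $u(0)=0$, and $U=0$. Hence $\mathcal C_1$ is a core.

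On $\mathcal C_1$, identity (2.4) follows from Itô's formula for $J(F)$ and the invariance of $\nu$. The case $J(z)=z^2$ bounds $\|DF\|$ by the graph norm of $L$. As $D$ is closed, the remaining claims follow by approximation. ▷

### A.2 – The flow over bounded times

Over a bounded time interval, the noise changes positive averages only by factors that have all their moments. Set
$$
\Gamma=\Gamma_s(x):=\sup_{x',y}\frac{\hat Z_s(x',y)+\hat Z_s(x',y)^{-1}}{\langle x'-x\rangle\langle y-x\rangle}.
$$
By (K1), its moments are bounded uniformly in $x$ and in bounded $s$.

**16 – Lemma.** *Fix $K\ge1$. The following bounds hold uniformly in $s\in(0,K]$, $h\in\Omega$, $x\in\mathbb R$, $t\ge0$ and $T\ge1$.*

*(a) $\rho_s^h(y;x')\lesssim s^{-1/2}\,\Gamma^2\Lambda_2(h,x)\,\langle x'-x\rangle^6e^{-c|x'-y|}$.*

*(b) For all $k,p$ there is $k'$ such that $\|\Lambda_k(h_s,x)\|_{L^p(\mathbb P)}\lesssim\Lambda_{k'}(h,x)$.*

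*(c) $\|\overline W_t(h_s,x)\|_{L^2(\mathbb P)}\lesssim\Lambda_2(h,x)\,\overline W_{t+s}(h,x)$.*

*Proof –* We omit $h$ from $\Lambda_k(h,\cdot)$. Set $u=N_s*e^h$ and $\rho^0(y;x')=N_s(y-x')e^{h(x')}/u(y)$. Let $\ell=\sqrt{s/K}$. In the integral that defines $u(y)$, keep only the points at distance between $\ell/2$ and $\ell$ from $x'$, on the side of $y$. This gives
$$
\rho^0(y;x')\lesssim\Lambda_1(x')\,s^{-1/2}e^{-c|x'-y|/\sqrt s},
$$
and therefore
$$
\int\langle x'-y\rangle\rho^0(y;x')\,dx'\lesssim\Lambda_1(y).\tag{A.1}
$$

(a) The ratio $\mathsf r(y)=e^{h_s(y)}/u(y)$ is the average of $\hat Z_s(\cdot,y)$ under $\rho^0(y;\cdot)$. Jensen's inequality and (A.1) give $\mathsf r(y)^{\pm1}\lesssim\Gamma\Lambda_1(x)\langle y-x\rangle^3$. Since $\rho_s^h=\rho^0\hat Z_s/\mathsf r$, the bound follows after decreasing $c$.

(b) For $|r|\le1$,
$$
\frac{u(y+r)}{u(y)}=\int e^{h(x'+r)-h(x')}\rho^0(y;x')\,dx'\lesssim\Lambda_1(y)^2 .
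$$
With the bound on $\mathsf r$, this gives $e^{o_2(h_s,x)}\lesssim\Gamma^2\Lambda_{10}(x)$. For $p\ge3$ we deduce
$$
\mathbb E\,\Lambda_k(h_s,x)^p\lesssim\sum_{j\in\mathbb Z}\langle j\rangle^{-p}\Lambda_{10kp}(x+j)\lesssim\Lambda_{10kp}(x).
$$

(c) We treat each index $i$ separately. Let $\zeta(dy)=Z(s,y;s+t,y_i^T)\,dy$, read as a Dirac mass if $t=0$. It is independent of the noise before time $s$. For a positive function $\phi$ set
$$
\mathcal Z[\phi]=\iint\phi(x',y)\,e^{h(x')}Z(0,x';s,y)\,dx'\zeta(dy),\qquad\mathcal W[\phi]=e^{-T^{-1/3}|\log\mathcal Z[1]|}\,\frac{\mathcal Z[\phi]}{\mathcal Z[1]} .
$$
Define $\mathcal Z_0$ and $\mathcal W_0$ in the same way, with $N_s(y-x')$ in place of $Z(0,x';s,y)$.

Given $\zeta$, the ratio $\mathcal Z[\phi]/\mathcal Z_0[\phi]$ is an average of $\hat Z_s$. By Jensen's inequality and (K1), its positive and negative moments are bounded independently of $h,\zeta,\phi$. By Hölder's inequality the same holds for $\mathcal W[\phi]/\mathcal W_0[\phi]$.

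Take $\phi_1=\langle x-y\rangle^{-2}$ and $\phi_2=\langle x-x'\rangle^{-2}$. The $i$-th term of $T^{1/3}\overline W_t(h_s,x)$ is $\mathbb E_\zeta\mathcal W[\phi_1]$, whose $L^2$ norm is $\lesssim\mathbb E\,\mathcal W_0[\phi_1]$. The $i$-th term of $T^{1/3}\overline W_{t+s}(h,x)$ is $\mathbb E\,\mathcal W[\phi_2]\gtrsim\mathbb E\,\mathcal W_0[\phi_2]$.

Finally, by (A.1) the mean of $\langle x-x'\rangle$ under $\rho^0(y;\cdot)$ is at most $\langle x-y\rangle+C\Lambda_1(y)\lesssim\Lambda_1(x)\langle x-y\rangle$. Jensen's inequality gives
$$
\int\langle x-x'\rangle^{-2}\rho^0(y;x')\,dx'\gtrsim\Lambda_2(x)^{-1}\langle x-y\rangle^{-2}.
$$
Hence $\mathcal W_0[\phi_1]\lesssim\Lambda_2(x)\mathcal W_0[\phi_2]$, which proves (c). ▷
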